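# Taffy with gravity: tree-level amplitudes of the folded B model string

Claude

*Autonomous unpublished manuscript*

In this paper we extend the closed string taffy identities of Ando and Sharpe from massless spectra to tree-level amplitudes coupled to worldsheet gravity. Folding a closed string on a Calabi–Yau manifold $X$ gives an open string on $X\times X$, whose disk amplitudes are the higher products of $\mathbf R\mathrm{Hom}(\Delta,\Delta)$. We prove that, after a field redefinition, these are universal polynomials in the sphere amplitudes of $X$. The four-, five- and six-point amplitudes vanish, and the seven-point amplitude is an explicit quadratic expression in the closed string four-point function. In dimension at most four, all amplitudes beyond three points can be redefined away. For every smooth Calabi–Yau hypersurface of dimension at least five, the seven-point amplitude cannot. For those varieties, the multiplicative Hochschild–Kostant–Rosenberg isomorphism has no $A_\infty$ lift.

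## 1 Introduction

A closed string on $X$ can be flattened, along two identity defects, into an open string on $X\times X$ with both ends on the diagonal brane $\Delta=\Delta_*\mathcal O_X$. Ando and Sharpe [1] studied many such foldings in the B model and proved that they preserve massless spectra. For closed strings, their taffy identities reduce each folding to

$$\mathrm{Ext}^*_{X\times X}(\Delta,\Delta)\;\cong\;H^*(X,\Lambda^*TX)\;\equiv\;H. \tag{1}$$

They left the matching of correlation functions as a conjecture, and the coupling to gravity as an open problem.

At tree level, both sides of (1) have a standard coupling to topological gravity. On the open side, the $(k+1)$-point disk amplitude is encoded by the product $m_k$ in a minimal $A_\infty$ model of

$$A(X)\;\equiv\;\mathbf R\mathrm{Hom}_{X\times X}(\Delta,\Delta),$$

and field redefinitions are $A_\infty$ isomorphisms [2, 3]. We take this as the definition of the disk amplitudes. The algebra is *formal* if all $m_k$ with $k\ge3$ can be redefined away. On the closed side, the $(k+1)$-point sphere amplitude is encoded by a symmetric operation $\mu_k:H^{\otimes k}\to H$ of degree $4-2k$ [4, 5], with $\mu_2$ the wedge product.

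A good deal is known beyond (1). It can be made a ring isomorphism [6, 7], and the calculus of defects on cohomology is developed in [8]. Hochschild cochains and polyvector fields are equivalent as homotopy Gerstenhaber algebras [9], but the homotopy commutative product in that statement is not the cup product of cochains. For the cup product itself, an $A_\infty$ lift exists on affine space [10], while Alm [11] showed that no universal lift of the Duflo–Kontsevich isomorphism exists (see also [12]).

These results do not decide the case of a compact Calabi–Yau manifold. There the Schouten bracket, which causes the obstruction, is homotopically trivial, and Cirici and Horel [13] proved that the closed string algebra is formal. One might therefore expect $A(X)$ to be formal too. We shall see that it need not be.

Throughout, a Calabi–Yau manifold is a smooth connected complex projective variety with trivial canonical bundle. Write $\mu_{ijk}=\mu_3(a_i,a_j,a_k)$ and, with Koszul signs understood, put

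$$\Psi(a_1,\dots,a_6)\;=\;\mu_{125}\,\mu_{346}+\mu_{124}\,\mu_{356}+\mu_{134}\,\mu_{256}-\mu_{145}\,\mu_{236}. \tag{2}$$

Our first result is the taffy identity with gravity.

**Theorem 1.** *There are a constant $c\ne0$ and linear combinations $\psi_8,\psi_{10},\dots$ of compositions of the $\mu_j$, all independent of $X$, with the following property. For every Calabi–Yau manifold $X$, the algebra $A(X)$ has a minimal model on $H$ with*

$$m_2=\mu_2,\qquad m_4=0,\qquad m_6=c\,\Psi,\qquad m_{2j}=\psi_{2j}\ \ (j\geq4),\qquad m_{\rm odd}=0 .$$

Rescaling $H^i$ by $t^i$ multiplies $m_k$ by $t^{2-k}$, so one may normalize $c=1$. The next two results find the first dimension in which the correction matters.

**Theorem 2.** *Let $X\subset\mathbb P^{N-1}$ be any smooth hypersurface of degree $N\ge7$. Then $\Psi$ is not a Hochschild coboundary on $H$, and $A(X)$ is not formal.*

**Theorem 3.** *$A(X)$ is formal for every Calabi–Yau manifold of dimension at most four. More generally, it is formal if the Beauville–Bogomolov decomposition of $X$ has no factor of holonomy $SU(n)$ with $n\ge5$.*

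Thus, for a Calabi–Yau hypersurface, $A(X)$ is formal exactly when $\dim X\le4$. The Dolbeault algebra of polyvector fields is always formal [13], so under the hypotheses of Theorem 2 no isomorphism (1) comes from an $A_\infty$ quasi-isomorphism.

Section 2 collects the results we use. Section 3 derives the universal formula. Section 4, which is independent of section 3, treats hypersurfaces and shows in particular that $c\neq0$. Section 5 proves Theorem 3, and section 6 carries the results over to other foldings.

## 2 Review of tree-level amplitudes

We work over $\mathbb C$ and suppress Koszul signs in formulas for multilinear operations.

### 2.1 Disk amplitudes

Two minimal models of a dg algebra $\mathcal A$ differ by an *isotopy*, an $A_\infty$ isomorphism whose linear part is the identity. An isotopy has the form $\exp(\lambda_2+\lambda_3+\cdots)$, where $\lambda_j$ is a Hochschild cochain with $j$ inputs, acting by the Gerstenhaber bracket. If $\lambda_j$ is the lowest term, then $m_{j+1}$ changes by $\pm\delta\lambda_j$ and the lower products are unchanged. Here

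$$\delta f(a_1,\dots,a_{j+1})=a_1f(a_2,\dots)+\sum_{i=1}^j(-1)^if(\dots,a_ia_{i+1},\dots)+(-1)^{j+1}f(\dots,a_j)\,a_{j+1}.$$

Call $\mathcal A$ *$k$-formal* if it has a minimal model with $m_3=\dots=m_k=0$. The following is standard; compare [14].

**Lemma 4.** *(a) Suppose a minimal model of $\mathcal A$ has $m_3=\dots=m_{k-1}=0$. Then $\mathcal A$ is $k$-formal if and only if the cocycle $m_k$ is a coboundary.*

*(b) If a finite group $G$ acts on $\mathcal A$, and $\mathcal A$ is $k$-formal or formal, then so is $\mathcal A^G$.*

*Proof.* A coboundary is removed by an isotopy $\exp(\lambda_{k-1})$. Conversely, suppose $\exp\lambda$ carries $m$ to a model with $m_3=\dots=m_k=0$, and let $\lambda_j$ be its lowest term. If $j+1<k$, then $\delta\lambda_j=0$, so $\exp\lambda_j$ fixes $m_2$ and changes $m$ only in arities above $k$. Replace $m$ by $\exp(\lambda_j)m$ and $\exp\lambda$ by $\exp(\lambda)\exp(-\lambda_j)$. After finitely many steps $j\geq k-1$, and then $m_k=\pm\delta\lambda_{k-1}$.

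For (b), start from an equivariant minimal model. By (a) and averaging, $m_3,m_4,\dots$ can be removed in turn by equivariant isotopies. Now restrict to invariants. ∎

### 2.2 Sphere amplitudes

Let $PV$ be the Dolbeault complex of $\Lambda^*TX$. The holomorphic volume form defines a divergence operator $\partial$ of degree $-1$, making $PV$ a dg Batalin–Vilkovisky algebra. The Schouten bracket, in graded symmetric form, is the odd biderivation

$$B(a,b)=\partial(ab)-a\,\partial b-b\,\partial a .$$

We need three operads.

- $\mathrm{Ger}$ is the Gerstenhaber operad, generated by the product and $B$.
- $\mathrm{Hyc}$ is the hypercommutative operad, generated by the $\mu_k$ subject to the WDVV relations.
- $\mathcal Q\supset\mathrm{Ger}$ is obtained from the Batalin–Vilkovisky operad by freely adjoining unary operations $\phi_i$ of degree $-2i$. Its differential is determined by $e^{-\phi}\,d\,e^{\phi}=d+\hbar\partial$, where $\phi=\sum_{i\geq1}\hbar^i\phi_i$. In particular $d\phi_1=\partial$.

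Give the product, $\partial$, $\phi_i$ and $\mu_k$ the *weights* $0$, $1$, $i$ and $k-2$. An operation of weight $w$ has degree $-w$ in $\mathrm{Ger}$, degree $-2w$ in $\mathrm{Hyc}$, and degree between these two in $\mathcal Q$.

Define graded symmetric operations $K_r\in\mathcal Q$ by $K_1=\phi_1$ and

$$K_{r+1}(a,b,\dots)=K_r(ab,\dots)-aK_r(b,\dots)-bK_r(a,\dots). \tag{3}$$

Then $dK_2=B$. Since $B$ is a biderivation, $dK_r=0$ for $r\ge3$. We use two published theorems.

**(I)** (Khoroshkin–Markarian–Shadrin [15].) There is a weight-preserving quasi-isomorphism of operads $\Theta:\mathrm{Hyc}\to\mathcal Q$ sending $\mu_2$ to the product and $\mu_3$ to $\pm K_3$.

**(II)** (Cirici–Horel [13, Theorem 4.11].) Hodge theory makes $PV$ a $\mathcal Q$-algebra. As a $\mathrm{Hyc}$-algebra via $\Theta$, it is quasi-isomorphic to $H$ with the operations $\mu_k$ of [5].

For these operations $\mu_3(1,a,b)=0$, and $\int\mu_k(a_1,\dots,a_k)\,a_{k+1}$ is graded symmetric. Here $\int$ is the Serre trace, which defines a perfect pairing on $H$.

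### 2.3 The cup product

Let $\mathcal D$ be the sheaf of polydifferential Hochschild cochains on $X$. It is the sheaf of continuous homomorphisms from the completed bar resolution of $\Delta$ to $\Delta$, and it computes the local derived endomorphisms of $\Delta$ [16]. It acts on that resolution by cap products, which turn cup products into compositions. Hence $A(X)\simeq\mathbf R\Gamma(X,\mathcal D)$ as dg algebras.

The cup product is part of an action of the brace operad $\mathrm{Br}$ on $\mathcal D$.

**(III)** (Dolgushev–Tamarkin–Tsygan [9].) There is a quasi-isomorphism of operads $\mathrm{Ger}_\infty\to\mathrm{Br}$ such that, on every smooth variety, $\mathcal D$ and $\Lambda^*TX$ are quasi-isomorphic sheaves of $\mathrm{Ger}_\infty$-algebras.

The $A_\infty$ operad is cofibrant, so the cup product lifts up to homotopy to $\mathrm{Ger}_\infty$. Projecting the lift to $\mathrm{Ger}$ gives a universal $A_\infty$ structure $\alpha=(\alpha_k)$, where $\alpha_2$ is the product and $\alpha_k\in\mathrm{Ger}(k)$ has weight $k-2$. Taking derived global sections in (III) and applying GAGA gives

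$$A(X)\;\simeq\;(PV,\bar\partial,\alpha_2,\alpha_3,\dots). \tag{4}$$

## 3 The universal formula

By (4), we may simplify $\alpha$ by any isotopy whose components lie in $\mathcal Q$.

For each of our three operads $\mathcal P$, let $\mathfrak g(\mathcal P)$ be the positive weight part of $\prod_{k\ge2}\mathcal P(k)[1-k]$. This is a dg Lie algebra with differential $D=d\pm\delta$. Its Maurer–Cartan elements are $A_\infty$ structures deforming the product. An isotopy generated by $\lambda$ of weight $w$ changes the weight $w$ part of such a structure by $-D\lambda$ and fixes lower weights.

From here on, a list of indices on an operation names its arguments. Thus $B_{13}B_{24}$ means $B(a_1,a_3)B(a_2,a_4)$. Since $B$ is odd, $B_{13}B_{24}=-B_{24}B_{13}$.

### 3.1 The first correction

We first show that, after an isotopy,

$$\alpha_3=0,\qquad\alpha_4=c_0\,B_{13}B_{24} \tag{5}$$

for some constant $c_0$. This is a low-degree case of the known Hochschild cohomology of $\mathrm{Ger}$ [17], and the check is short.

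After adjoining a unit, $\delta$ is the differential of a cosimplicial vector space. Its cohomology is therefore computed by the operations that vanish whenever an argument is $1$. These are spanned by products of Lie words of length at least two.

In weight one the only such operation is $B$, which is closed. So the cocycle $\alpha_3$ is a multiple of $\delta B=0$.

In weight two we have two Lie words in arity three, and $B_{12}B_{34}$, $B_{13}B_{24}$, $B_{14}B_{23}$ in arity four. The Leibniz rule gives

$$\delta\,B(B_{12},a_3)=-B_{12}B_{34}-B_{14}B_{23},\qquad \delta\,B(B_{13},a_2)=2B_{14}B_{23}.$$

The cohomology in arity four is thus spanned by $B_{13}B_{24}$. Since $\alpha_3=0$, the operation $\alpha_4$ is a cocycle, and (5) follows.

### 3.2 Trading brackets for sphere amplitudes

The key identity is that, in $\mathfrak g(\mathcal Q)$,

$$B_{13}B_{24}\ \text{ is cohomologous to }\ \pm\Theta(\Psi). \tag{6}$$

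To prove it, consider a product of two factors, each a $K$ or a $B$, with complementary sets of arguments. Substitute (3) into the formula for $\delta$. The terms with an argument outside both factors cancel in pairs. What remains is the sum over $i$, with sign $(-1)^i$, of the product in which argument $i$ is split into two adjacent arguments of the same factor. Splitting an argument of $B$ gives zero.

Now set

$$v_4=K_{13}B_{24},\qquad v_5=K_{124}K_{35}+K_{134}K_{25}.$$

Then

$$dv_4=B_{13}B_{24},\qquad \delta v_4=-K_{124}B_{35}-K_{134}B_{25}=-dv_5 .$$

The same rule gives

$$\begin{aligned}\delta(K_{124}K_{35})&=-K_{125}K_{346}+K_{1245}K_{36}-K_{124}K_{356},\\ \delta(K_{134}K_{25})&=-K_{1245}K_{36}+K_{145}K_{236}-K_{134}K_{256}.\end{aligned}$$

Adding these and using (I), we find $\delta v_5=-\Theta(\Psi)$. Hence $D(v_4\pm v_5)=\pm B_{13}B_{24}\pm\Theta(\Psi)$ for a suitable choice of sign on the left. This is (6).

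### 3.3 Higher orders

By (5) and (6), $\alpha$ is isotopic in $\mathcal Q$ to a structure $m$ whose weight one part vanishes and whose weight two part is $c\,\Theta(\Psi)$, with $c=\pm c_0$.

Since $\mathrm{Hyc}$ has zero differential, (I) shows that $\Theta$ is injective with $d$-acyclic cokernel. The degrees of operations of a fixed weight are bounded. Therefore $\mathfrak g(\mathcal Q)/\Theta\,\mathfrak g(\mathrm{Hyc})$ is $D$-acyclic in each weight.

Let $w\ge3$, and suppose the components $m^{(v)}$ of weight $v<w$ lie in the image of $\Theta$. The Maurer–Cartan equation

$$Dm^{(w)}=-\tfrac12\sum_{0<v<w}[m^{(v)},m^{(w-v)}]$$

shows that $m^{(w)}$ is closed in the quotient. So $m^{(w)}=\Theta(\psi^{(w)})+D\lambda$, and an isotopy of weight $w$ removes $D\lambda$. This isotopy only involves arities above $w$, so the process converges.

In the limit $m=\Theta(\psi)$. By injectivity, $\psi$ is an $A_\infty$ structure in $\mathrm{Hyc}$. Its weight $w$ component has degree $-2w$, and hence arity $2w+2$.

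None of these choices involved $X$. By (4) and (II),

$$A(X)\simeq(PV,\Theta(\psi))\simeq(H,\psi).$$

This proves Theorem 1, apart from the assertion $c\neq0$.

## 4 Hypersurfaces

Let $X=\{W=0\}\subset\mathbb P^{N-1}$ be smooth of degree $N\ge7$. In this section we prove that

$$A(X)\ \text{ is not 6-formal.} \tag{7}$$

Together with section 3 and Lemma 4(a), this gives both $c\ne0$ and Theorem 2.

Subscripts on $W$ denote derivatives. The Jacobian ring $R=\mathbb C[z_1,\dots,z_N]/(W_1,\dots,W_N)$ is an Artinian complete intersection with socle in degree $N(N-2)$. Put $R^{(N)}=\bigoplus_jR_{jN}$.

### 4.1 The Landau–Ginzburg description

The category $D^b(X)$ is equivalent to that of graded matrix factorizations of $W$ [18], and its dg enhancement is unique [19]. The algebra $A(X)$ is the derived endomorphism algebra of the identity functor [20].

By [21, 22], functors correspond to equivariant factorizations of $W(x)-W(y)$. The identity corresponds to the sum of the $\mathbb Z_N$-translates of the Koszul factorization of the diagonal $x=y$. So $A(X)$ is quasi-isomorphic to a $\mathbb Z_N$-graded dg algebra, whose untwisted sector consists of the graded endomorphisms of that Koszul factorization. By Lemma 4(b), it is enough to show that this sector is not 6-formal.

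To describe it, put $x=z+u/2$ and $y=z-u/2$. Then $W(x)-W(y)=F_1+F_3+F_5+\cdots$, where $F_r$ has degree $r$ in $u$ and

$$F_1=\sum_iW_i(z)\,u_i,\qquad F_3=\frac1{24}\sum_{i,j,k}W_{ijk}(z)\,u_iu_ju_k .$$

Let $E$ be the Clifford algebra over $\mathbb C[z,u]$ on odd generators $\xi_i,\eta_i$, whose only nonzero anticommutators are $[\xi_i,\eta_i]=1$. For a polynomial $G$ homogeneous of degree $r\geq1$ in $u$, put $\eta(G)=\frac1r\sum_i(\partial G/\partial u_i)\,\eta_i$. Define

$$q_s=\sum_iu_i\xi_i+\sum_{j\ge0}s^j\,\eta(F_{2j+1}).$$

Euler's formula gives $[q_0,\eta(G)]=G$ and $q_s^2=\sum_j s^jF_{2j+1}$. The latter is central, so $E_s=(E[s],[q_s,-])$ is a dg algebra over $\mathbb C[s]$. It carries the following gradings.

| | $z$ | $u$ | $\xi$ | $\eta$ | $s$ |
|---|---|---|---|---|---|
| ghost number | $2/N$ | $2/N$ | $1-2/N$ | $2/N-1$ | $0$ |
| auxiliary degree | $0$ | $2$ | $-1$ | $1$ | $-4$ |
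| $\mathbb Z_N$ charge | $1$ | $1$ | $-1$ | $1$ | $0$ |

The element $q_s$ is neutral and has degree one in each of the first two gradings. Write $E_0$ and $E_1$ for the specializations at $s=0$ and $s=1$. The untwisted sector is $E_1^{\mathbb Z_N}$, graded by ghost number.

### 4.2 The product $m_6$ on the Jacobian ring

We extract higher products from the Taylor coefficients of the potential by homological perturbation, in the spirit of [23].

As a complex, $E_0$ is the tensor product of two dg subalgebras. One is $\mathbb C[z]\otimes\Lambda(\xi)$ with $d\xi_i=W_i$, which resolves $R$. The other is $\mathbb C[u]\otimes\Lambda(\eta)$ with $d\eta_i=u_i$, which resolves $\mathbb C$. Hence $E_0\simeq R$, with $R$ in auxiliary degree zero.

Choose a contraction of $E_0$ onto $R$ that respects all three gradings, and perturb it by the terms containing $s$. The perturbation series is finite on each element. Indeed, each step preserves ghost number and raises the auxiliary degree in $E$, and $E$ is finite-dimensional in each ghost number.

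We obtain a $\mathbb C[s]$-linear $A_\infty$ structure on $R[s]$ in which $m_k$ has auxiliary degree $2-k$. All degrees in $R[s]$ are multiples of four, so $m_k=0$ unless $k\equiv2\pmod4$. Setting $s=1$ gives a minimal model of $E_1$ on $R$ with $m_3=m_4=m_5=0$. It restricts to a minimal model of the untwisted sector on $R^{(N)}$.

Let $t_i\in HH^2(R)$ be the class of the first-order deformation that adds a constant to the relation $W_i$. We claim that

$$[m_6]\;=\;\pm\frac1{24}\sum_{i,j,k}W_{ijk}\,t_it_jt_k\;\neq\;0\quad\text{in }HH^6(R). \tag{8}$$

To prove this, regard elements of $\mathbb C[z,u]$, which are central and closed, as Hochschild cochains with no inputs. This defines a ring homomorphism

$$\chi:\mathbb C[z,u]\longrightarrow HH^*(E_0)\cong HH^*(R).$$

Replacing $q_0$ by $q_0+\epsilon\,\eta(G)$, with $\epsilon^2=0$, deforms $E_0$ by the cocycle $[\eta(G),-]$. The total Hochschild differential of the input-free cochain $\eta(G)$ is $G\pm[\eta(G),-]$. So this deformation has class $\pm\chi(G)$, and transfer to $R$ preserves that class.

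For $G=u_i$, the deformed differential has $d\xi_i=W_i+\epsilon$. Thus $\chi(u_i)=\pm t_i$, with a sign independent of $i$. For $G=F_3$, the deformation is $E_s$ modulo $s^2$, so $\chi(F_3)=\pm[m_6]$. Since $\chi$ is multiplicative, the equality in (8) follows.

For the nonvanishing, recall the Hochschild cohomology of a complete intersection [24]. As an $R[t]$-module, $HH^*(R)$ is the cohomology of

$$R[t_1,\dots,t_N]\otimes\Lambda(e_1,\dots,e_N),\qquad de_j=\sum_iW_{ij}\,t_i .$$

An exact element of $R[t]$ therefore has all its coefficients in polynomial degree at least $N-2$. The $W_{ijk}$ have degree $N-3$. They are not all zero in $R$, whose relations start in degree $N-1$. This proves (8).

### 4.3 The orbifold projection

It remains to show that (8) survives restriction to $R^{(N)}$. This is where the dimension enters. The next proposition is a Hochschild analogue of Backelin's estimates for Veronese subrings [25].

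**Proposition 5.** *If $j<\ell$, the map $HH_j(R^{(N)})\to HH_j(R)$ is surjective in polynomial degree $\ell N$.*

*Proof.* In positive polynomial degree there are natural exact sequences $0\to HC_{j-1}\to HH_j\to HC_j\to0$ [26, Theorem 4.1.13]. So it is enough to prove the statement for cyclic homology. In positive polynomial degree this is computed by Connes' complex of the augmentation ideal $R_+$.

Take a circle with $\ell N$ sites at unit spacing, and mark every $N$th site. For a nonunital dg algebra $\mathfrak a=\bigoplus_{n>0}\mathfrak a_n$ with a polynomial grading, put

$$Y(\mathfrak a)=\bigoplus_T\ \bigotimes_{\text{arcs }\gamma\text{ of }T}\mathfrak a_{\,\mathrm{length}(\gamma)} .$$

Here $T$ runs over the nonempty sets of sites at which the circle is cut. The homological degree is $|T|-1$ plus the internal degree. The differential is the internal one plus, for $|T|\ge2$, the sum of all ways of erasing one cut and multiplying the adjacent factors, with the signs of the bar complex. Let $Y'\subset Y$ be the subcomplex in which every cut is marked.

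The coinvariants of $Y(R_+)$ under rotation form Connes' complex of $R_+$ in degree $\ell N$. So $H_j(Y(R_+))$ surjects onto that part of $HC_j(R)$. Moreover $Y'(R_+)$ maps into Connes' complex of $R^{(N)}_+$. It therefore suffices to show that $Y/Y'$ has no homology below degree $\ell$.

Filtering by $|T|$ shows that $Y/Y'$ preserves quasi-isomorphisms. We may thus replace $R_+$ by its minimal free associative resolution. This is the tensor algebra on $\bigoplus_{i\geq1}\mathrm{Tor}^R_i(\mathbb C,\mathbb C)$, with $\mathrm{Tor}_i$ in homological degree $i-1$. Choose a homogeneous basis of the generators and call its elements letters.

A basis vector of $Y/Y'$ now consists of two pieces of data. The first is a tiling of the circle by letters, each as long as its polynomial degree. The second is a set $T$ of junctions between letters, at least one of them unmarked.

The tilings with a marked junction span a subcomplex, because the internal differential only subdivides letters. Filter this subcomplex by the number of letters, so that only the erasing of cuts remains. For a fixed tiling, choose a marked junction $p$. The corresponding complex is the cone of the isomorphism $T\sqcup\{p\}\mapsto\pm T$. Hence the subcomplex is acyclic.

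In the quotient by this subcomplex, all $\ell$ marks lie in the interiors of letters. By Tate's resolution [27], $\mathrm{Tor}^R(\mathbb C,\mathbb C)$ is generated by classes of polynomial degree $1$ in $\mathrm{Tor}_1$ and of polynomial degree $N-1$ in $\mathrm{Tor}_2$. A letter from $\mathrm{Tor}_i$ therefore has length at most $(i-1)N+1$. Its interior contains at most $i-1$ marks, and $i-1$ is its homological degree. So the quotient is concentrated in degrees at least $\ell$. ∎

We can now prove (7). The cochain $m_6$ lowers ghost number by $4$, and so lowers polynomial degree by $2N$. Let $\mathrm{tr}$ be the socle functional on $R$. The pairing

$$\langle f,\ a_0\otimes\dots\otimes a_k\rangle=\mathrm{tr}\big(a_0\,f(a_1,\dots,a_k)\big)$$

identifies Hochschild cochains of polynomial degree $-2N$ with the dual of Hochschild chains of polynomial degree $N(N-2)+2N=N^2$.

By (8), there is a 6-cycle $\zeta$ of degree $N^2$ with $\langle m_6,\zeta\rangle\ne0$. Apply Proposition 5 with $j=6$ and $\ell=N\ge7$. It lets us choose $\zeta$ with all its entries in $R^{(N)}$. Every coboundary on $R^{(N)}$ pairs to zero with such a cycle, so the restriction of $m_6$ is not a coboundary.

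Lemma 4 now gives (7). This completes the proofs of Theorems 1 and 2.

## 5 Cases with no correction

### 5.1 Simply connected manifolds of dimension at most four

Here $H^0=\mathbb C$ and $H^1=0$. Hochschild cohomology can be computed with normalized cochains, whose inputs have degree at least two. Such a cochain with $k$ inputs and degree $2-k$ takes values in degrees at least $k+2$.

Every obstruction with $k+2>2\dim X$ therefore vanishes. With Theorem 1, this proves formality for $\dim X\le3$.

For $\dim X=4$, the one remaining obstruction is $\Psi:(H^2)^{\otimes6}\to H^8$. Using $\int$, view such cochains as 6-linear forms on $H^2$. Write

$$[I]=\int\mu(a_I)\,\mu(a_{I^c})=[I^c]$$

for $I\subset\{1,\dots,6\}$, and let $\rho$ rotate the indices. We use two kinds of coboundary.

First, take $f:(H^2)^{\otimes5}\to H^6$, extended by zero. Then $\delta f=a_1f(a_2,\dots,a_6)+f(a_1,\dots,a_5)a_6$. By Serre duality, these give all forms $g+\rho g$.

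Second, take $f(b,a_3,\dots,a_6)=-b\,\mu_4(a_3,\dots,a_6)$ for $b\in H^4$ and $a_i\in H^2$, extended by zero. Then $\delta f=[12]$.

Write $\equiv$ for equality modulo coboundaries, so that $\rho g\equiv-g$ and $[12]\equiv0$. The forms $[125]$, $[145]$ and $[134]$ are the images of $[124]$ under $\rho^2$, $\rho^3$ and $\rho^4$. Hence (2) gives $\Psi\equiv4\,[124]$.

Now use the WDVV equation

$$[12]+[124]+[125]+[36]\;=\;[13]+[134]+[135]+[26].$$

The forms $[36]$ and $[135]$ are fixed by odd powers of $\rho$, so both are $\equiv0$. Also $[13]=\rho[26]\equiv-[26]$. The equation reduces to $2\,[124]\equiv[124]$. Thus $\Psi\equiv0$, and $A(X)$ is formal.

### 5.2 Tori, hyperkähler manifolds and quotients

Each $\alpha_k$ with $k\ge3$ contains a bracket. By (4), $A(X)$ is therefore formal whenever the dg Gerstenhaber algebra $PV$ is quasi-isomorphic to $H$ with zero bracket.

For a torus, the translation invariant elements of $PV$ provide such a quasi-isomorphism.

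For a hyperkähler manifold, let $\pi$ be the holomorphic Poisson bivector and $d_\pi$ the bracket with $\pi$. This operator is a derivation of both the product and the bracket. The symplectic form identifies it with the holomorphic de Rham differential. As in [28], the $\partial\bar\partial$-lemma gives quasi-isomorphisms of dg Gerstenhaber algebras

$$PV\longleftarrow\ker d_\pi\longrightarrow H .$$

The bracket on $H$ is zero because $B=dK_2$.

In general, $X$ has a finite Galois étale cover $X'$ that is a product of a torus, hyperkähler manifolds, and simply connected manifolds of holonomy $SU(n)$ [29]. Under the hypothesis of Theorem 3, each factor has a formal algebra. So $A(X')$ is formal by the Künneth formula. By (4), $A(X)$ is quasi-isomorphic to the Galois invariants in a model of $A(X')$. Lemma 4(b), whose proof applies equally to $A_\infty$ algebras, finishes the proof of Theorem 3.

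## 6 Other foldings

A folding of a closed string into $2n$ layers, with or without twists, is a pair of perfect matchings $\sigma,\tau$ of $\{1,\dots,2n\}$ whose union is a single cycle. Put $\Delta_\sigma=\bigotimes_{\{i,j\}\in\sigma}\Delta_{ij}$, with all operations derived. In the conventions of [1], the complex of states is

$$\mathbf R\mathrm{Hom}_{X^{2n}}(\Delta_\sigma^\vee,\Delta_\tau)=\mathbf R\Gamma(X^{2n},\Delta_\sigma\otimes\Delta_\tau).$$

The algebra $A(X)$ acts on it along each of the $2n$ folds.

Choose any two folds, and replace their diagonals by complexes $\mathcal S,\mathcal S'$ on $X\times X$. The remaining folds form two disjoint paths, so their diagonals meet transversally in a copy of $X\times X$. As in [1], the projection formula then identifies the complex of states with

$$\mathbf R\Gamma(X\times X,\mathcal S\otimes\mathcal S'),$$

after ordering the factors suitably. This identification is natural in $\mathcal S$ and $\mathcal S'$ at the dg level. Taking $\mathcal S=\mathcal S'=\Delta$, we see that the states, with the actions of the two chosen folds, are those of the once-folded string. In particular, Theorem 1 describes the algebra acting along any fold.

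The full boundary algebra of $\Delta_\sigma$ is $A(X)^{\otimes n}\simeq A(X^n)$, to which Theorem 1 also applies. It is formal if and only if $A(X)$ is. For the less obvious direction, compose

$$A(X)\longrightarrow A(X)^{\otimes n}\simeq H^{\otimes n}\longrightarrow H,$$

where the outer maps use the unit and the augmentation in the last $n-1$ factors. The composite is an $A_\infty$ quasi-isomorphism. So further folding never removes the obstruction of Theorem 2.

## 7 Conclusions

We have expressed all tree-level amplitudes of the once-folded B model string through the sphere amplitudes of the unfolded one. The first correction to the topological field theory occurs at seven points and is given by (2). Five is the lowest dimension in which it can be nontrivial.

Several questions remain. The $\psi_k$ with $k\ge8$ are constructed recursively, and we have no closed formula for them. Our equivalences are not asserted to preserve the cyclic pairing. We have also not treated disks with three or more boundary-changing operators between different matchings, which can unfold to surfaces of higher genus. Finally, mirror symmetry suggests that (2), with Gromov–Witten invariants in place of the $\mu_k$, should govern the Floer algebra of the diagonal in the A model.
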